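# The quantum Lorentz gas at arbitrary coupling: Boltzmann limit, self-averaging and diffusion in every dimension d ≥ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the linear Boltzmann equation, with the full T-matrix, for a quantum particle among Poisson scatterers of density $\varepsilon\to0$. Earlier theorems required dimension three, a small scatterer potential, a fixed kinetic time and an average over the scatterers. We remove all four restrictions. The approximation holds with a power rate for $\varepsilon^{-\kappa}$ mean free times, and so yields quantum diffusion. The proof uses neither diagrams nor a Born series.

## 1. Model and results

Let $d\ge2$. Let $V$ be real and measurable on $\mathbb R^d$, with $|V(x)|\le C_n\langle x\rangle^{-n}$ for every $n$. No size, sign or smoothness condition is imposed. Let $\omega$ be a Poisson process of intensity $\varepsilon\in(0,1)$, and put
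$$H=H^\omega=H_0+W,\qquad H_0=-\tfrac12\Delta,\qquad W=\sum_{y\in\omega}V_y,\qquad V_y=V(\cdot-y).$$
Write $\psi(t)=e^{-itH/\varepsilon}\psi$ and $D=-i\nabla$. Let $\mathrm{Op}(a)$ be the Weyl quantisation of $a(\varepsilon x,p)$. This is the model of [Mi] in microscopic coordinates, with $\varepsilon=\hbar$ and the coupling constant included in $V$. Other intensities $\rho\varepsilon$ reduce to this one by rescaling.

Let $G_0(z)=(H_0-z)^{-1}$ and $e_p(x)=e^{ip\cdot x}$. For $p\ne0$, let $e_p^+$ solve $e_p^+=e_p-G_0(p^2/2+i0)Ve_p^+$. Inner products are antilinear in the first entry. Define $\mathcal T(q,p)=\langle e_q,Ve_p^+\rangle$ and
$$\mathcal Ca(X,p)=(2\pi)^{1-d}\int\delta\big(\tfrac{q^2}2-\tfrac{p^2}2\big)\,|\mathcal T(q,p)|^2\,\big(a(X,q)-a(X,p)\big)\,dq .$$
The Markov semigroup $P_t=\exp t(p\cdot\nabla_X+\mathcal C)$ is the linear Boltzmann evolution of observables. We set $P_ta(X,0)=a(X,0)$.

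### Previous results

Eng and Erdős [EE] derived the Boltzmann equation for $d=3$, small smooth radial $V$, and modulated plane waves. They remark that their method works for $d\ge3$. Mikkelsen [Mi] treated $d=3$ and small nonnegative Schwartz $V$. His data are bounded in the semiclassical Sobolev space of order $5d+5$, or are uniform $L^2$ limits of such data. Both theorems concern expectations at fixed $t$. I know of no stronger result for this model.

More is known in the different, weak-coupling regime: the kinetic limit [EY], self-averaging on the lattice [Ch], and diffusion [ESY, He]. Black, Drogin and Hernández [BDH] proved time-averaged diffusion for the weak Gaussian Anderson model in $d\ge2$ without diagrams; see also [Fu]. These works rely on each scatterer being weak.

### New results

**Theorem 1.** There is $N=N(d)$, and for each $\alpha\in(0,1)$ there is $\kappa=\kappa(d,\alpha)>0$, with the following property. Let $I\subset(0,\infty)$ be a compact interval. Let $\|\psi\|=1$ and $a\in C_b^\infty(\mathbb R^{2d})$, with $\hat\psi$ and $a$ supported in $\{p^2/2\in I\}$. Then for $0\le t\le\varepsilon^{-\kappa}$,
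$$\mathbb P\Big(\big|\langle\psi(t),\mathrm{Op}(a)\psi(t)\rangle-\langle\psi,\mathrm{Op}(P_ta)\psi\rangle\big|>\varepsilon^\kappa\|a\|_{C^N}\Big)\le C(d,V,I,\alpha)\,\varepsilon^{1-\alpha}.$$

For a family $\psi_\varepsilon$, consider the conditions
$$\text{(L)}\quad\lim_{\rho\to0}\limsup_{\varepsilon\to0}\|1_{|D|<\rho}\psi_\varepsilon\|=0,\qquad\qquad\text{(H)}\quad\lim_{\rho\to\infty}\limsup_{\varepsilon\to0}\|1_{|D|>\rho}\psi_\varepsilon\|=0 .$$

**Theorem 2.** Let $\psi_\varepsilon$ be any deterministic bounded family in $L^2$ with Wigner measure $\mu_0$. Assume that $V\ge0$ or that (L) holds. Then for all $t\ge0$ and $a\in\mathcal S(\mathbb R^{2d})$,
$$\langle\psi_\varepsilon(t),\mathrm{Op}(a)\psi_\varepsilon(t)\rangle\longrightarrow\int P_ta\,d\mu_0$$
in probability, and hence in every $L^q(\mathbb P)$ with $q<\infty$. Under (L) and (H), the convergence is almost sure along every sequence with $\sum\varepsilon_n^\beta<\infty$ for some $\beta<1$.

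Theorem 2 contains Theorems 1.1–1.3 of [Mi].

**Theorem 3.** Suppose that, for almost every $k>0$, $\mathcal T(p,p)\ne0$ on the whole sphere $|p|=k$. Fix a unit vector $\psi\in L^2$, and let $t\to\infty$ as $\varepsilon\to0$, with $t\le\varepsilon^{-\kappa(d,1/2)}$. Then for $b\in C_b(\mathbb R^d)$,
$$\int b\big(\varepsilon x/\sqrt t\big)\,|\psi(t)(x)|^2dx\longrightarrow\int|\hat\psi(p)|^2\Big(\int b\,d\gamma_{|p|}\Big)dp$$
in probability. Here $\gamma_k$ is the centred Gaussian with covariance $\int_{\mathbb R}\mathbb E[p_0\otimes p_u]\,du$, where $(p_u)$ is the stationary jump process generated by $\mathcal C$ on $|p|=k$.

By the optical theorem, the hypothesis says that the total cross-section is positive. It holds, for instance, for every radial compactly supported $V$ with $\int V\neq0$. Indeed, $\mathcal T(p,p)$ is then analytic in $|p|>0$ and tends to $\int V$ at infinity.

The exponent $\kappa$ is small and not optimised. We do not claim almost sure convergence in the continuous limit $\varepsilon\to0$.

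### Method

From [BDH] we take the following scheme: bound the resolvent in $\ell^p$ norms in the perturbative range, push the bound past the kinetic scale by monotonicity, and combine concentration with a self-consistent equation.

Three further arguments handle strong scatterers. First, we solve small clusters exactly and treat their coupling as a sparse random matrix (§3). Second, a weighted moment estimate controls the order-one jumps of the Poisson noise (§4). Third, near an added scatterer we replace plane waves by $e_p^+$ (§5). This gives the collision operator directly, without a time average.

## 2. Preliminaries

### Notation

Fix a compact interval $J\subset(0,\infty)$ with $I$ in its interior. Let $\theta=\theta(p)\in[0,1]$ be smooth, radial, compactly supported in $p\neq0$, and equal to $1$ near $\{p^2/2\in J\}$.

Let $N_0(d)$ derivatives suffice in the Calderón–Vaillancourt theorem for amplitudes. Fix an even integer $s>2d+N_0+2$, and put
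$$w=\langle x\rangle^{-s},\qquad U=V/w^2,\qquad b_0=4s+2.$$
Subscripts on $w$ and $U$ denote translates. For a small $\delta>0$, chosen last, put
$$M=\varepsilon^{-\delta},\qquad \eta_0=\varepsilon M,\qquad\eta=\varepsilon/M,\qquad R=\varepsilon^{-1/(2d)} .$$
**Exponents $C$ in $M^C$ depend only on $d$.** Implicit constants may depend on $d,V,I,\delta$ and the orders of moments. We assume $\varepsilon$ is small.

We write $\|\cdot\|_{(q)}$ for the $L^q(\mathbb P)$ norm and $S_r$ for the Schatten classes. Let $\chi_j$, $j\in\mathbb Z^d$, be the indicator of the unit cube centred at $j$, and $\tilde\chi_j$ that of the tripled cube. Define $\|u\|_{\mathcal X}=(\sum_j\|\chi_ju\|^{10})^{1/10}\le\|u\|$.

### Standard facts

Let $\operatorname{Re}z$ lie in a compact subset of $(0,\infty)$, and let $0\le\operatorname{Im}z\le1$. The kernel $g_z$ of $G_0(z)$ is $O(|x|^{1-d})$ for $|x|\le1$. For $|x|\ge1$, it and its derivatives are $O(|x|^{-(d-1)/2}e^{-c'|x|\operatorname{Im}z})$. Each $z$-derivative costs at most a factor $\langle x\rangle$. Thus $wG_0(z)w$ is compact and $C^{N_0+1}$ in $z$, and
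$$\|w_xG_0w_y\|\lesssim\langle x-y\rangle^{-1/2},\qquad\|G_0\|_{\mathcal X^*\to\mathcal X}\lesssim1 .\tag{1}$$
The second bound is Young's inequality, since $\langle j\rangle^{-(d-1)/2}\in\ell^5$.

By the theorems of Agmon and Kato [Ag, K1], the equation $u=-G_0(z)Qu$ has no nonzero solution with $wu\in L^2$ when $Q$ is real, bounded and rapidly decaying.

We also use the Mecke formula [LP]:
$$\mathbb E\sum_{y\in\omega}F(y,\omega)=\varepsilon\int\mathbb EF(y,\omega+y)\,dy .$$

### Deterministic lemmas

For a finite multiset $Y\subset\mathbb R^d$, let $S_Yu=(w_yu)_{y\in Y}$, $U_Y=\bigoplus_{y\in Y} U_y$ and $\Gamma_Y=S_YG_0(z)S_Y^*$.

**Lemma 4.** For each $n$, the inverse $(1+\Gamma_YU_Y)^{-1}$ is bounded uniformly over $\#Y\le n$ and $z$ as above.

*Proof.* Suppose $(1+\Gamma_YU_Y)f=0$. Then $u=-G_0S_Y^*U_Yf$ satisfies $f=S_Yu$ and $u=-G_0(\sum_YV_y)u$, so $f=0$. Invertibility follows from the Fredholm alternative.

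Translate each component to the origin. The entries of $\Gamma_Y$ then depend continuously in norm on $z$ and $y-y'$. By (1), they vanish as $|y-y'|\to\infty$. Every sequence $(Y,z)$ has a subsequence along which $z$ converges and each difference $y-y'$ converges or tends to infinity. The operators then converge in norm to a direct sum of invertible operators of the same form. Hence their inverses stay bounded. ∎

In particular, $Z(z)=(1+wG_0(z)wU)^{-1}$ is $C^{N_0+1}$, and $we_p^+=Z(p^2/2)we_p$. Using larger values of $s$ shows that $\mathcal T$ is smooth for $p\ne0$.

Put $K_y=1+\sup_x\#(\omega\cap B(x,1))/\langle x-y\rangle$. All moments of $K_y$ are bounded uniformly in $\varepsilon$, and
$$W^\sharp(x):=\sum_{y'\in\omega}|V_{y'}(x)|\lesssim K_y\langle x-y\rangle .$$
Thus $H$ is almost surely essentially self-adjoint on $C_c^\infty$, by the Faris–Lavine theorem. Write $G(z)=(H-z)^{-1}$.

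**Lemma 5.** For $m\in\frac12\mathbb N_0$, $|z|\lesssim1$ and $|\operatorname{Im}z|=\eta$,
$$\|\langle x-y\rangle^{\pm m}G(z)\langle x-y\rangle^{\mp m}\|\lesssim(K_y/\eta)^{2m+1}.$$

*Proof.* Take $y=0$ and $u=Gf$. Let $\rho$ be $\langle x\rangle^m$ times a smooth cutoff at a large radius. Then $(H-z)\rho u=\rho f-\nabla\rho\cdot\nabla u-\frac12(\Delta\rho)u$. Caccioppoli's inequality gives
$$\|\langle x\rangle^{m-1}\nabla u\|\lesssim K_0\|\langle x\rangle^{m-1/2}u\|+\|\langle x\rangle^mf\|.$$
Removing the cutoff yields $\eta\|\langle x\rangle^mu\|\lesssim\|\langle x\rangle^mf\|+K_0\|\langle x\rangle^{m-1/2}u\|$. Induct on $m$, and take adjoints for the other sign. ∎

**Lemma 6.** Let $G$ be the resolvent of any self-adjoint operator on $L^2$.

(a) Let $B$ map $L^2$ into a Banach space, with $\|B\|\lesssim1$. Suppose $\eta_0\|BG(E+i\eta_0)\|^2\le m$ for all $E$ in a compact interval $J'$, where $m\ge1$. Then, for $E$ in a compact subset of its interior and $0<\eta'\le\eta_0$,
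$$\big\|B|G(E+i\eta')|^{1/2}\big\|^2\lesssim m\,(\eta_0/\eta')\log(1/\eta_0).$$

(b) (Kato smoothing [K2].) If $B$ is bounded with values in a Hilbert space, then
$$\int_J\|BG(E\pm i\eta)g\|^2dE\le4\pi\sup_{E\in J}\|BG(E+i\eta)B^*\|\,\|g\|^2 .$$

*Proof.* For (a), integrate the scalar inequality
$$\frac1{|\lambda-E-i\eta'|}\lesssim\frac{\eta_0}{\eta'}\Big(1+\int_{J'}\frac{\eta_0}{|\lambda-E'-i\eta_0|^2}\,\frac{dE'}{|E'-E|+\eta_0}\Big)$$
against the spectral measure of $B^*\ell$, where $\ell$ is a unit functional.

For (b), put $z=E+i\eta$ and expand $\|\int_JG(\bar z)B^*h(E)\,dE\|^2$ using
$$G(z')G(\bar z)=\frac{G(z')-G(\bar z)}{E'-E+2i\eta}.$$
Convolution with $(E+2i\eta)^{-1}$ has norm at most $2\pi$ on Hilbert-valued $L^2$. The claim follows by duality, and the other sign is symmetric. ∎

### Probabilistic lemmas

The first is a version of a theorem of Tropp [T1].

**Lemma 7.** Let $A$ be an $n\times n$ matrix. Suppose its entries are bounded by $A_\infty$, and its rows and columns have Euclidean norm at most $A_2$. Let $O$ contain each index independently, with a common probability at most $\varepsilon$. With $\ell=\log2n$,
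$$\big\|\,\|A_{O\times O}\|\,\big\|_{(q)}\lesssim\varepsilon\|A\|+(\varepsilon\ell)^{1/2}A_2+\ell A_\infty .$$

*Proof.* The diagonal contributes at most $A_\infty$. The off-diagonal part is four times the average, over all index sets $P$, of the block $(O\cap P)\times(O\setminus P)$. It therefore suffices to bound $A_{O\times O'}$, where $O'$ is an independent copy of $O$.

The matrix Chernoff inequality [T2, Theorem 1.1] implies that the $L^q(\mathbb P)$ norm of $\|\sum_{j\in O}v_jv_j^*\|$ is $\lesssim\varepsilon\|\sum_jv_jv_j^*\|+\ell\max_j|v_j|^2$. Conditionally on $O$, this bounds $\|A_{O\times O'}\|^2$ by
$$\varepsilon\|A_{O\times[n]}\|^2+\ell\max_l\sum_{j\in O}|A_{jl}|^2 .$$
Apply it again to the rows of $A$, and in its scalar form with a union bound. The two random quantities are then bounded in $L^q$ by $\varepsilon\|A\|^2+\ell A_2^2$ and $\varepsilon A_2^2+\ell A_\infty^2$, respectively. ∎

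The second is a Rosenthal-type inequality. Write $\mathsf D_yF=F(\omega+y)-F(\omega)$.

**Lemma 8.** Let $r\ge2$ be even, let $\omega$ be Poisson with locally finite intensity $\nu$, and let $F\in L^r(\mathbb P;S_r)$. Then, with all norms in $S_r$,
$$\mathbb E\|F-\mathbb EF\|^r\lesssim_r\mathbb E\Big(\int\|\mathsf D_yF\|^2d\nu\Big)^{r/2}+\mathbb E\int\|\mathsf D_yF\|^rd\nu .$$

*Proof.* First let $\nu$ be finite, $F$ bounded and $\mathbb EF=0$. For the polynomial $\Phi(A)=\operatorname{tr}(A^*A)^{r/2}$, Hölder's inequality gives
$$\Phi(A+B)-\Phi(A)-\Phi'(A)B\lesssim\|A\|^{r-2}\|B\|^2+\|B\|^r .$$
Give the points independent uniform arrival times in $[0,1]$, and let $\omega_u$ consist of those that have arrived by time $u$. Put $A=\mathbb E[F\mid\omega_u]$ and $B_y=\mathbb E[\mathsf D_yF\mid\omega_u]$. The process $\omega_u$ has the bounded generator $\int\mathsf D_y\,d\nu$. Therefore
$$\frac d{du}\mathbb E\Phi(A)=\mathbb E\int\big(\Phi(A+B_y)-\Phi(A)-\Phi'(A)B_y\big)d\nu .$$
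The inequalities of Young, Jensen and Gronwall give the claim.

In general, truncate $F$ radially, which is a 2-Lipschitz operation, and condition on the points in a large ball. This increases the right side by at most a constant factor. Then pass to the limit. ∎

## 3. A priori resolvent bounds

From now on $z=E+i\eta$ with $E\in J$, and $G=G(z)$, unless stated otherwise.

**Proposition 9.** For every $q<\infty$,
$$\Big\|\sup_{E\in J}\|G\chi_0\|_{L^2\to\mathcal X}\Big\|_{(q)}\lesssim M^3 .$$
The same holds after adding one deterministic point to $\omega$, uniformly in its position.

*Proof.* **Finite volume.** Let $L=\varepsilon^{-12}$, and let $Y$ consist of the scatterers in the cubes with $|j|\le L$. The omitted potential is $O(K_0L^{-1}\langle x\rangle^2)$. By Lemma 5,
$$\|(G-G^Y)\chi_0\|\lesssim K_0^6L^{-1}\eta^{-6}\le K_0^6.$$
Since $\|G^Y\|\le\eta^{-1}$, it suffices to prove the bound for $G^Y$ outside an event of probability $O(\varepsilon^{n_0})$, for arbitrary $n_0$. Constants may now depend on $n_0$.

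Choose intervals $J\Subset J'\Subset J''\Subset(0,\infty)$. Write $S=S_Y$ and $\Gamma=\Gamma_Y$ at $z_0=E+i\eta_0$, with $E\in J''$.

**Clusters.** Join points of $Y$ at distance at most $R$, and call the components clusters. A cluster with more than $n$ points forces $n$ Poisson points into a ball of radius $nR$. This has probability $\lesssim L^d(\varepsilon R^d)^n=L^d\varepsilon^{n/2}$. Fix $n$ large and discard this event. Each unit cube then holds at most $n$ points, so $\|S\|\lesssim1$.

Let $\Gamma^{\rm cl}$ be the part of $\Gamma$ that is block diagonal with respect to the clusters. By (1) and Lemma 4, both $\Gamma^{\rm cl}$ and $(1+\Gamma^{\rm cl}U_Y)^{-1}$ are bounded.

**Coupling between clusters.** Split $g_{z_0}=g^{\rm near}+g^{\rm far}$ smoothly at scale $R$, with supports in $|x|\le R/2$ and $|x|\ge R/4$, respectively. Then $\|g^{\rm near}\|_1\lesssim R^d$. Hence $\|w_yG^{\rm near}w_{y'}\|\lesssim R^d|y-y'|^{-s}$ for $|y-y'|>R$. By Schur's test, the near part contributes $O(R^{2d-s})$ to $\Gamma-\Gamma^{\rm cl}$.

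For $h\in\mathbb R^d$, consider the scalar matrix $A^h=(g^{\rm far}(j-l+h))_{j,l\in\mathbb Z^d}$. It satisfies
$$A_\infty\lesssim R^{-1/2},\qquad A_2\lesssim\eta_0^{-1/2},\qquad\|A^h\|\lesssim\eta_0^{-1}.$$
The first two bounds follow from the kernel estimates. For the third, note that $|\widehat{g^{\rm far}}|\lesssim\eta_0^{-1}+R^d\lesssim\eta_0^{-1}$. Also, $(H_0-z_0)g^{\rm far}$ is supported in $|x|\le R$ and has bounded derivatives. So $|\widehat{g^{\rm far}}(p)|\lesssim R^d|p|^{-d-1}$ for large $p$, and Poisson summation gives the claim.

Let $O$ be the set of occupied cubes. Lemma 7 gives $\|\,\|A^h_{O\times O}\|\,\|_{(q)}\lesssim M^{-1/2}\log(1/\varepsilon)$. Adding a deterministic point amounts to conditioning on one cube being occupied. This costs a factor $\varepsilon^{-1/q}$, which is harmless for large $q$.

Since $w_y\lesssim w_j$ for $y$ in cube $j$,
$$\|SG^{\rm far}S^*\|\lesssim\|S_OG^{\rm far}S_O^*\|\le\Big(\iint w(x)^2w(x')^2\,\|A^{x-x'}_{O\times O}\|^2dx\,dx'\Big)^{1/2}.$$
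The left side is $O(\varepsilon^{-2})$-Lipschitz in $E$. Apply Markov's inequality with large $q$ on an energy grid of mesh $\varepsilon^3$. Outside an event of probability $O(\varepsilon^{n_0})$, we obtain $\|SG^{\rm far}S^*\|\le M^{-1/4}$ for all $E\in J''$.

Taking a block diagonal part does not increase the norm. So $\|\Gamma-\Gamma^{\rm cl}\|=o(1)$, and
$$\|\Gamma\|+\|(1+\Gamma U_Y)^{-1}\|\lesssim1 .$$

**Passing from $\eta_0$ to $\eta$.** We have $\eta_0\|SG_0(z_0)\|^2=\|\operatorname{Im}\Gamma\|\lesssim1$. Likewise $\eta_0\|G_0(z_0)\|_{L^2\to\mathcal X}^2\lesssim1$ by (1). Apply Lemma 6(a) to $H_0$ with $\eta'=\eta_0$, once with $B=S$ and once with the inclusion into $\mathcal X$. It shows that $G_0(z_0)S^*$ maps into $\mathcal X$ with norm $\lesssim\log(1/\varepsilon)$, for $E\in J'$.

The identity
$$G^Y=G_0-G_0S^*U_Y(1+\Gamma U_Y)^{-1}SG_0$$
now gives $\eta_0\|G^Y(z_0)\|^2_{L^2\to\mathcal X}\lesssim\log^2(1/\varepsilon)$ on $J'$. Lemma 6(a), applied to $H^Y$, gives $\|G^Y(z)\|_{\mathcal X^*\to\mathcal X}\lesssim M^2\log^3(1/\varepsilon)$ on $J$. This implies the proposition. ∎

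Define $\Lambda_r(x,y)=\|w_xGw_y\|_{S_r}$. It is symmetric in $x,y$ because $H$ is real.

**Proposition 10.** There is a stationary field $\Xi_y\ge K_y$, with $\|\Xi_y\|_{(q)}\lesssim M^3$ for all $q$, such that for $r\ge d+1$ and $E\in J$,
$$\|\Lambda_r(y,\cdot)\|_{L^\infty}+\|\Lambda_r(y,\cdot)\|_{L^{10}}+\eta^{1/2}\|\Lambda_r(y,\cdot)\|_{L^2}\le\Xi_y .\tag{2}$$
This holds for both $G^\omega$ and $G^{\omega+y}$. Moreover,
$$\|\Lambda_r(x,y)\|_{(q)}\lesssim\varepsilon^{-b_0}\langle x-y\rangle^{-s},\qquad\big\|\,\|w_yG\psi\|\,\big\|_{(q)}\lesssim\varepsilon^{-b_0}\|w_y\psi\| .\tag{3}$$

*Proof.* It suffices to take $r=d+1$. On a cube, the embedding $H^1\to L^2$ belongs to $S_r$. Caccioppoli's inequality therefore gives
$$\|\chi_jG\chi_l\|_{S_r}\lesssim K_j\|\tilde\chi_jG\chi_l\|+\|\tilde\chi_j\chi_l\| .\tag{4}$$
Also,
$$\Lambda_r(x,y)\lesssim\sum_{j,l}w(j-x)w(l-y)\|\chi_jG\chi_l\|_{S_r}.\tag{5}$$
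Together with Lemma 5, these imply (3).

Solutions of $(H-z)u=0$ on the tripled cube satisfy the local bound $\|\chi_ju\|_\infty\lesssim K_j^d\|\tilde\chi_ju\|$. Restricting such solutions to the unit cube is therefore a Hilbert–Schmidt map. So there is $B_j$, with $\|B_j\|_{S_2}\lesssim K_j^d$, such that $\chi_jG\chi_l=B_j\tilde\chi_jG\chi_l$ whenever $\tilde\chi_j\chi_l=0$.

For these $l$, write $\|\chi_jG\chi_l\|_{S_2}^2=\sum_i\|\chi_lG^*\tilde\chi_jB_j^*f_i\|^2$ with an orthonormal basis $(f_i)$, and apply Minkowski's inequality. Use (4) for the other $l$. For $\varrho\in\{2,10\}$ this gives
$$\Big(\sum_l\|\chi_jG\chi_l\|_{S_r}^\varrho\Big)^{1/\varrho}\lesssim K_j^d\big(1+\|G^*\tilde\chi_j\|_{L^2\to\ell^\varrho L^2}\big).$$
Now $G^*$ is the complex conjugate of $G$. For $\varrho=10$, use Proposition 9. For $\varrho=2$, use also $\eta\|G\tilde\chi_j\|^2\le\|\tilde\chi_jG\tilde\chi_j\|$. By (5), the $L^{10}$ and $L^2$ terms in (2) have the required moments, even after taking the supremum over $E$.

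The $L^\infty$ term is controlled by the $L^{10}$ term, since $w_x\asymp w_{x'}$ for $|x-x'|\le1$. Define $\Xi_y$ as $K_y$ plus these suprema for the two configurations. ∎

**Truncation rule.** For all $m,q,n$ we have
$$\|\Xi_y^m1_{\Xi_y>M^4}\|_{(q)}\lesssim\varepsilon^n.$$
In the integrals below, the other factors have integrable moment bounds of polynomial size, by (3). By Hölder's and Minkowski's inequalities, we may therefore replace $\Xi_y^m$ by $M^{4m}$, at the cost of an error $O(\varepsilon^n)$ for any $n$. We call this *truncation*.

## 4. A local law

Let $\mathcal E_y=\{\omega\cap B(y,R)=\emptyset\}$ and $\xi_y=\|w_y(G-G_0(z))w_y\|$. Put $\gamma=1/(48d)$ and $c=\gamma/(8d)$.

**Proposition 11.** If $\delta$ is small enough in terms of $d$, then uniformly in $E\in J$,
$$\mathbb P\big(\mathcal E_y\cap\{\xi_y>\varepsilon^c\}\big)\lesssim M^C\varepsilon^{4b_0}.$$

*Proof.* **Step 1: fluctuations.** The resolvent identity gives $\mathsf D_yG=-Gw_yT_yw_yG$, where
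$$T_y=U_y-U_yw_yG^{\omega+y}w_yU_y=U_y(1+w_yGw_yU_y)^{-1},\qquad\|T_y\|\lesssim\Xi_y .$$
Let $F_x=wGw_x$, let $r>d$ be even, and write $\Lambda=\Lambda_r$. We will use two values of $r$, both depending only on $d$. We have
$$\|\mathsf D_yF_x\|_{S_r}\lesssim\Xi_y\Lambda(0,y)\Lambda(y,x).$$
Interpolation in (2) gives $\|\Lambda(x,\cdot)\|_{L^4}\le\Xi_x\eta^{-3/16}$. Thus
$$\varepsilon\int\Lambda(0,y)^2\Lambda(y,x)^2dy\le M\varepsilon^{1/4}\,\Xi_0^2\Xi_x^2.$$
Lemma 8 and truncation yield
$$\mathbb E\|F_x-\mathbb EF_x\|_{S_r}^r\lesssim M^C\varepsilon^{r/8}+\varepsilon\int\mathbb E\big[\Xi_y^r\Lambda(0,y)^r\Lambda(y,x)^r\big]dy .\tag{6}$$

Take $x=0$ and $r=4d$. The last term is then $\lesssim\varepsilon M^C$. For an independent copy $\omega'$,
$$T_0(\omega)-T_0(\omega')=-T_0(\omega)\big(F_0(\omega)-F_0(\omega')\big)T_0(\omega').$$
Consequently,
$$\big\|\,\|T_y-\mathbb ET_y\|\,\big\|_{(2)}\lesssim M^C\varepsilon^{1/(4d)} .\tag{7}$$

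**Step 2: the self-energy.** By stationarity and Plancherel's theorem,
$$\int w_y(\mathbb ET_y)w_y\,dy=\Sigma(D),\qquad\Sigma(p)=\int V-\mathbb E\langle Ve_p,G^{\omega+0}Ve_p\rangle .$$
We have $\operatorname{Im}\Sigma\le0$ and $|\partial^\beta\Sigma|\lesssim M^3$ for every $\beta$. Put $G_\Sigma=(H_0+\varepsilon\Sigma(D)-z)^{-1}$. We claim that
$$\sup_x\|w(G_\Sigma-G_0)w_x\|\lesssim M^C\varepsilon^{1/3}.\tag{8}$$

For $v\in[0,1]$, let $\ell_v=p^2/2+v\varepsilon\Sigma(p)-z$. On the support of $1-\theta$ we have $|\ell_1^{-1}-\ell_0^{-1}|\lesssim\varepsilon M^3$. It remains to study the kernels
$$\mathsf k_v(x)=\int\theta\, e^{ip\cdot x}\ell_v^{-1}dp.$$
Since $|\ell_v|\ge\eta$, we have $|\ell_0|\lesssim M^4|\ell_v|$. Hence $\int\theta|\ell_v|^{-1}dp\lesssim M^5$.

Each angular derivative of $\ell_v^{-1}$ costs at most $\varepsilon M^3/\eta=M^4$. Stationary phase on each sphere therefore gives $|\mathsf k_v(x)|\lesssim M^C\langle x\rangle^{-1/2}$.

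On the other hand, $\partial_v\mathsf k_v=-\varepsilon\int\theta\Sigma e^{ip\cdot x}\ell_v^{-2}dp$. The radial derivative of $\ell_v$ is bounded below in modulus. One radial integration by parts gives $|\partial_v\mathsf k_v(x)|\lesssim M^C\varepsilon\langle x\rangle$. So
$$|\mathsf k_1-\mathsf k_0|\lesssim M^C\min(\langle x\rangle^{-1/2},\varepsilon\langle x\rangle)\le M^C\varepsilon^{1/3}.$$
Since $w\in L^2$, this proves (8).

**Step 3: the mean.** Let $f,g\in C_c^\infty$ be unit vectors, and put $h=G_\Sigma^*wg$, which is a Schwartz function. Take expectations in $\langle(H-\bar z)h,Gw_xf\rangle=\langle h,w_xf\rangle$. Using the Mecke formula and $V_yG^{\omega+y}=w_yT_yw_yG$, we get
$$\langle g,(\mathbb EF_x-wG_\Sigma w_x)f\rangle=-\varepsilon\int\mathbb E\langle w_yh,(T_y-\mathbb ET_y)w_yGw_xf\rangle\,dy .$$
Since $|\ell_1|^{-2}\le\eta^{-1}\operatorname{Im}\ell_1^{-1}$, (8) gives $\|h\|^2\lesssim M^C/\eta$. Also $\mathbb E\|Gw_xf\|^2\lesssim M^3/\eta$. By Cauchy–Schwarz, (7) and (8),
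$$\sup_x\|\mathbb EF_x-wG_0w_x\|\lesssim M^C\varepsilon^{1/(4d)} .\tag{9}$$

**Step 4: off-diagonal decay.** Fix an even $r$ with $cr\ge4b_0$. Use (1), (2), (9) and the inequality $\|A\|_{S_r}^2\le\|A\|\|A\|_{S_{r/2}}$. They give
$$\|\mathbb EF_x\|_{S_r}\lesssim M^C(\varepsilon^{1/(8d)}+\langle x\rangle^{-1/4}).$$
Combining this with (6), for $|x|\le\varepsilon^{-6}$ we obtain
$$\mathbb E\Lambda(0,x)^r\lesssim M^C\langle x\rangle^{-\gamma r}+\varepsilon\int\mathbb E\big[\Xi_y^r\Lambda(0,y)^r\Lambda(y,x)^r\big]dy .\tag{10}$$
For $|x|>\varepsilon^{-6}$, (10) follows directly from (3).

Define
$$\mathcal Q=\int\langle x\rangle^{\gamma r/2}\,\mathbb E\Lambda(0,x)^r\,dx,$$
which is finite by (3). By stationarity and symmetry, the last expectation in (10) equals $\mathbb E[\Xi_0^r\Lambda(0,-y)^r\Lambda(0,x-y)^r]$. Multiply (10) by $\langle x\rangle^{\gamma r/2}$ and integrate in $x$. In the last term, use
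$$\langle x\rangle^{\gamma r/2}\lesssim\langle y\rangle^{\gamma r/2}+\langle x-y\rangle^{\gamma r/2},\qquad\int\Lambda(0,x)^rdx\le\Xi_0^r.$$
Since $\gamma r/2>d$, truncation gives
$$\mathcal Q\lesssim M^C+\varepsilon M^C\mathcal Q .$$
For small $\delta$ the last term can be absorbed. Hence $\mathcal Q\lesssim M^C$.

**Step 5: conditioning.** We have $\mathbb P(\mathcal E_0^c)\lesssim\varepsilon^{1/2}$. Let $\mathbb E'$ denote expectation given $\mathcal E_0$. Under $\mathbb E'$, the process is Poisson with intensity $\varepsilon1_{|y|>R}$. Moreover $\mathbb E'\le2\mathbb E$ on nonnegative variables. Apply Lemma 8 as in Step 1, and use $\Lambda(0,y)\le\Xi_y$:
$$\mathbb E'\|F_0-\mathbb E'F_0\|^r\lesssim M^C\varepsilon^{r/8}+\int_{|y|>R}\mathbb E\big[\Xi_y^{2r}\Lambda(0,y)^r\big]dy\lesssim M^C\big(\varepsilon^{r/8}+R^{-\gamma r/2}\mathcal Q\big).$$
Here $R^{-\gamma r/2}=\varepsilon^{2cr}$. Also, $\|\mathbb E'F_0-\mathbb EF_0\|\lesssim M^3\varepsilon^{1/4}$ by Cauchy–Schwarz. With (9), we get $\mathbb E'\xi_0^r\lesssim M^C\varepsilon^{2cr}$. Markov's inequality and stationarity finish the proof. ∎

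## 5. Adding one scatterer

Define
$$\Omega_yu(x)=(2\pi)^{-d/2}\int e^{ip\cdot y}\,e_p^+(x-y)\,\theta(p)\hat u(p)\,dp .$$
Plancherel's theorem in $y$ gives $\int\|w_y\Omega_yu\|^2dy\lesssim\|u\|^2$.

**Proposition 12.** Let $\psi$ be a deterministic unit vector, and let $u=u^\omega=G^\omega(z)\psi$. Uniformly in $E\in J$,
$$\mathbb E\|W^\sharp u\|^2\lesssim M^C\varepsilon\,\mathbb E\|u\|^2+1,\tag{11}$$
$$\int\mathbb E\|w_y(u^{\omega+y}-\Omega_yu)\|^2dy\lesssim M^C\big(\varepsilon^{2c}\,\mathbb E\|u\|^2+1\big).\tag{12}$$

*Proof.* From $u^{\omega+y}=u-G^{\omega+y}V_yu$ and (2),
$$\|w_xu^{\omega+y}\|\lesssim\|w_xu\|+\Xi_y\|w_yu\| .\tag{13}$$
Apply the Mecke formula to $\|W^\sharp u\|^2=\sum_y\int|V_y|W^\sharp|u|^2$. This bounds the expectation by a constant times $\varepsilon\int\mathbb E[K_y\|w_yu^{\omega+y}\|^2]dy$. Now (13) and truncation give (11).

The other resolvent identity, $u^{\omega+y}=u-GV_yu^{\omega+y}$, reads
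$$(1+w_yG_0w_yU_y)\,w_yu^{\omega+y}=w_yu-w_y(G-G_0)w_yU_y\,w_yu^{\omega+y}.$$
Let $Z_y$ be the translate of $Z(z)$ to $y$. Then
$$\|w_yu^{\omega+y}-Z_yw_yu\|\lesssim\xi_y\Xi_y\|w_yu\|,\qquad\xi_y\lesssim\Xi_y.$$
We square this bound, integrate in $y$ and take expectations, splitting into three events.

- On $\{\xi_y\le\varepsilon^c\}$, truncation gives $M^C\varepsilon^{2c}\mathbb E\|u\|^2+1$.
- On $\mathcal E_y\cap\{\xi_y>\varepsilon^c\}$, Cauchy–Schwarz, Proposition 11 and (3) give $M^C$.
- On $\mathcal E_y^c$, truncate first and then use $1_{\mathcal E_y^c}\le\#(\omega\cap B(y,R))$. The Mecke formula and (13) give
$$M^C\varepsilon\iint_{|y-y'|<R}\mathbb E\|w_yu^{\omega+y'}\|^2dy\,dy'+1\lesssim M^C\big(\varepsilon R^d\,\mathbb E\|u\|^2+1\big).$$
Here $\varepsilon R^d=\varepsilon^{1/2}\le\varepsilon^{2c}$.

Finally, Plancherel's theorem in $y$ gives
$$\int\|Z_yw_yu-w_y\Omega_yu\|^2dy=\int|\hat u(p)|^2\,\big\|\big(Z(z)-\theta(p)Z(p^2/2)\big)we_p\big\|^2dp .$$
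The last norm is $\lesssim|p^2/2-z|$, because $Z$ is Lipschitz and $\theta=1$ near the energy shell. So the integral is $\lesssim\|(H_0-z)u\|^2=\|\psi-Wu\|^2$. Now use (11). ∎

For real $a$, put $\mathfrak q_y(u)=-2\operatorname{Im}\langle V_yu,\mathrm{Op}(a)u\rangle$. This is the quadratic form of $i[V_y,\mathrm{Op}(a)]$.

**Lemma 13.** There is $N=N(d)$ such that, for real $a$ supported in $\{p^2/2\in I\}$,
$$|\mathfrak q_y(u)-\mathfrak q_y(v)|\lesssim\|a\|_{C^N}\|w_y(u-v)\|\big(\|w_yu\|+\|w_yv\|\big),\tag{14}$$
$$\int\mathfrak q_y(\Omega_yu)\,dy=\langle u,\mathrm{Op}(\mathcal Ca)u\rangle+O\big(\varepsilon\|a\|_{C^N}\|u\|^2\big).\tag{15}$$

*Proof.* The weight $w^{-1}$ is a polynomial. Commute it through $\mathrm{Op}(a)$ and apply Calderón–Vaillancourt. This gives $\|w_y\mathrm{Op}(a)w_y^{-1}\|\lesssim\|a\|_{C^N}$, and hence (14). Taylor's formula in $X$ similarly gives
$$\big\|\langle x-y\rangle^{-1}w_y\big(\mathrm{Op}(a)-a(\varepsilon y,D)\big)w_y^{-1}\big\|\lesssim\varepsilon\|a\|_{C^N}.$$
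So in (15) we may replace $\mathrm{Op}(a)$ by $a(\varepsilon y,D)$ inside $\mathfrak q_y$. The left side becomes
$$(2\pi)^{-d}\iiint e^{i(p-p')\cdot y}\,\mathsf c(\varepsilon y,p',p)\,\overline{\hat u(p')}\hat u(p)\,dp\,dp'\,dy,$$
where $\mathsf c(X,p',p)=\theta(p')\theta(p)\langle e_{p'}^+,i[V,a(X,D)]e_p^+\rangle$.

Replace both momentum arguments of $\mathsf c$ by $(p+p')/2$. The difference contains a factor $p-p'$. Integration by parts in $y$ and Calderón–Vaillancourt bound its contribution by $O(\varepsilon\|a\|_{C^N}\|u\|^2)$. What remains is the Weyl quantisation of $\mathsf c(\varepsilon x,p,p)$.

To compute this symbol, put $g=Ve_p^+$ and $\tilde a=a(X,D)-a(X,p)$. Subtracting the constant does not change the commutator, and $\tilde ae_p=0$. Since $e_p^+=e_p-G_0(p^2/2+i0)g$,
$$-2\operatorname{Im}\langle g,\tilde ae_p^+\rangle=2\operatorname{Im}\langle g,\tilde a\,G_0(p^2/2+i0)g\rangle=2\pi\langle g,\tilde a\,\delta(H_0-p^2/2)g\rangle=\mathcal Ca(X,p).$$
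As $\theta=1$ on the support of $\mathcal Ca$, (15) follows. ∎

## 6. Proof of Theorem 1

We may assume that $a$ is real and $\|a\|_{C^N}=1$. Let $t\le M$, so that $\tau_*:=t/\varepsilon\le1/\eta$.

### Regularity of the symbol

The semigroup $P_t$ preserves energy supports and contracts the supremum norm. Moreover,
$$\|P_ta\|_{C^N}\lesssim(1+t)^N .\tag{16}$$
To see this, differentiate using $\partial_X$, $\partial_{|p|}$ and the rotation fields in $p$. The fields $\partial_X$ commute with the generator. Because $\mathcal T$ is smooth, commuting any product of these fields with the generator gives terms with fewer momentum derivatives and no greater total order. Duhamel's formula and induction prove (16).

### A smooth source

Choose $f\in C_c^\infty(J)$ equal to $1$ on $I$, and put $\check f(\tau)=(2\pi)^{-1}\int f(E)e^{-iE\tau}dE$. Let $\psi'=e^{iMH_0}\psi$ and
$$\Psi(\tau)=\int_{-\infty}^\tau e^{-i(\tau-\sigma)H}e^{\eta\sigma}\check f(\sigma+M)\psi'\,d\sigma .$$
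Then
$$\int_{\mathbb R} e^{iE\tau}e^{-\eta\tau}\Psi(\tau)\,d\tau=-ie^{-iEM}f(E)\,G(E+i\eta)\psi' .\tag{17}$$
For $0\le\tau\le1/\eta$, the rapid decay of $\check f$ gives
$$\Psi(\tau)=e^{-i\tau H}e^{-iMH}f(H)\psi'+O(\varepsilon).$$
In particular $\|\Psi(\tau)\|\lesssim1$.

Since $\mathbb EW(x)^2\lesssim\varepsilon$, Duhamel's formula bounds $(e^{i\sigma H}-e^{i\sigma H_0})\psi'$ by $O(|\sigma|\varepsilon^{1/2})$ in $L^2(\mathbb P;L^2)$. Also $e^{-iMH_0}f(H_0)\psi'=\psi$. Therefore
$$\mathbb E\|\Psi(\tau)-e^{-i\tau H}\psi\|^2\lesssim M^2\varepsilon,\qquad0\le\tau\le1/\eta .\tag{18}$$
It thus suffices to study $F=\langle\Psi(\tau_*),\mathrm{Op}(a)\Psi(\tau_*)\rangle$.

### The mean

We have $\int\|G(E+i\eta)\psi'\|^2dE=\pi/\eta$. By (17) and Plancherel's theorem, (12) gives
$$\int_0^{\tau_*}\!\!\int\mathbb E\|w_y(\Psi^{\omega+y}-\Omega_y\Psi)\|^2dy\,d\tau\lesssim M^C\varepsilon^{2c}/\eta .\tag{19}$$
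Likewise, (11) shows that $W^\sharp\Psi$, and hence $H_0\Psi$, is square integrable over $[0,\tau_*]$, space and $\mathbb P$. This justifies the following computation.

Put $a_\tau=P_{t-\varepsilon\tau}a$, and define $\mathfrak q_y$ using $a_\tau$. Since $i[H_0,\mathrm{Op}(a_\tau)]=\varepsilon\,\mathrm{Op}(p\cdot\nabla_Xa_\tau)$,
$$\frac d{d\tau}\langle\Psi,\mathrm{Op}(a_\tau)\Psi\rangle=\sum_{y\in\omega}\mathfrak q_y(\Psi)-\varepsilon\langle\Psi,\mathrm{Op}(\mathcal Ca_\tau)\Psi\rangle+O\big(M^N|\check f(\tau+M)|\big).$$
By the Mecke formula, the sum has expectation $\varepsilon\int\mathbb E\,\mathfrak q_y(\Psi^{\omega+y})\,dy$.

Replace $\Psi^{\omega+y}$ by $\Omega_y\Psi$. By (14), (16), (19) and Cauchy–Schwarz, the time-integrated error is
$$\lesssim\varepsilon M^C(\varepsilon^{2c}/\eta)^{1/2}\eta^{-1/2}\lesssim M^C\varepsilon^c.$$
By (15), the first two terms then cancel up to $O(\varepsilon^2M^N)$. Integrating, and using (18) at $\tau=0$, we obtain
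$$\big|\mathbb EF-\langle\psi,\mathrm{Op}(P_ta)\psi\rangle\big|\lesssim M^C\varepsilon^c .\tag{20}$$

### The fluctuations

Let $\mathcal G=\{y:\Xi_y\le M^4\}$. For any $g$ with $\|g\|\lesssim1$, possibly random, put
$$m_y(g)=\int_J\big(\|w_yG(z)g\|^2+\|w_yG(\bar z)g\|^2\big)dE .$$
The spectral theorem gives $\int m_y(g)\,dy\lesssim1/\eta$. Lemma 6(b) gives $m_y(g)\lesssim\Xi_y$.

Let $\mathcal S\subset\mathcal G$ have finite measure, and apply Lemma 6(b) to $Bg=(w_yg)_{y\in\mathcal S}\in L^2(\mathcal S;L^2)$. By Schur's test, Hölder's inequality and (2), $\|BGB^*\|\le M^4|\mathcal S|^{9/10}$. Hence $\int_{\mathcal S}m_y(g)\,dy\lesssim M^4|\mathcal S|^{9/10}$. Taking level sets, we get
$$|\{y\in\mathcal G:m_y(g)>\lambda\}|\lesssim\min\big((\eta\lambda)^{-1},M^{40}\lambda^{-10}\big).$$
Consequently,
$$\int_{\mathcal G}m_y(g)^2dy\lesssim M^C\eta^{-8/9},\qquad\int_{\mathcal G}m_y(g)^{18}dy\lesssim M^C .\tag{21}$$

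Now invert (17), and use $\mathsf D_yG=-GV_yG^{\omega+y}$ and (13). This gives
$$|\langle g,\mathsf D_y\Psi(\tau_*)\rangle|\lesssim\Xi_y\,m_y(g)^{1/2}m_y(\psi')^{1/2},\qquad\|\mathsf D_y\Psi(\tau_*)\|^2\lesssim\Xi_y^3m_y(\psi') .$$
For $y\in\mathcal G$ it follows that
$$|\mathsf D_yF|\lesssim M^C\big(m_y(\psi')+m_y(\mathrm{Op}(a)\Psi(\tau_*))\big).$$
For $y\notin\mathcal G$, use $|\mathsf D_yF|\lesssim\min(1,\|\mathsf D_y\Psi(\tau_*)\|)$. By (3) and truncation, these $y$ contribute $O(\varepsilon^n)$ in Lemma 8, for every $n$.

Lemma 8 with $r=18$, together with (21), now gives
$$\mathbb E|F-\mathbb EF|^{18}\lesssim M^C\big((\varepsilon\eta^{-8/9})^9+\varepsilon\big)\lesssim M^C\varepsilon .\tag{22}$$

Finally, choose $\kappa=\delta$ so small that all the earlier conditions hold, $(C+1)\delta<c$ in (20), and $(C+18)\delta\le\alpha$ in (22). Markov's inequality in (18) and (22), combined with (20), proves Theorem 1. ∎

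## 7. Proofs of Theorems 2 and 3

Suppose $\hat\psi$ is supported in a fixed compact subset of $\{p\ne0\}$. Let $\theta_2\in C_c^\infty(\mathbb R^d\setminus\{0\};[0,1])$ be radial and equal to $1$ on that set. Since $P_t\theta_2=\theta_2$, Theorem 1 gives
$$\|(1-\theta_2(D))\psi(t)\|\to0\quad\text{in probability}.\tag{23}$$
Also $\mathrm{Op}(a)\theta_2(D)=\mathrm{Op}(\theta_2a)+O(\varepsilon)$. So for such data we may replace any observable $a\in C_b^\infty$ by $\theta_2a$.

### Proof of Theorem 2

By density, take $a\in C_c^\infty$ real, and write $A=\mathrm{Op}(a)$.

**Data satisfying (L) and (H).** Let $\theta_1\in C_c^\infty(\mathbb R^d\setminus\{0\};[0,1])$ be radial. The family $\theta_1(D)\psi_\varepsilon$ has Wigner measure $\theta_1^2\mu_0$. Theorem 1 and (23) give it the limit $\int\theta_1^2P_ta\,d\mu_0$. Let $\theta_1$ increase to $1$ on $\{p\neq0\}$, and use unitarity, (L) and (H).

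Only countably many cutoffs are needed. So the Borel–Cantelli lemma, with $\alpha=1-\beta$, gives the almost sure statement.

**General data.** It suffices to find, in any sequence $\varepsilon\to0$, a subsequence along which the claim holds. Pass to one along which the distributions of $|p|$ under $|\hat\psi_\varepsilon|^2dp$ converge weakly on $[0,\infty]$.

Split $\psi_\varepsilon=\psi^0+\psi^1+\psi^\infty$ at the frequencies $\rho_\varepsilon$ and $1/\rho_\varepsilon$. If $\rho_\varepsilon\to0$ slowly enough, then $\psi^1$ satisfies (L) and (H). The Wigner measures of $\psi^0$ and $\psi^1$ are $1_{p=0}\mu_0$ and $1_{p\ne0}\mu_0$. The part $\psi^1$ has already been treated.

*High frequencies.* Outside an event of probability at most $\sum_j\varepsilon^{(d+1)\langle\varepsilon j\rangle}\lesssim\varepsilon$, each cube $j$ holds at most $(d+1)\langle\varepsilon j\rangle$ points. Then $|W(x)|\lesssim\langle\varepsilon x\rangle$, so $\|(H-i)A\|\lesssim1$. With $v=(H_0+i)^{-1}\psi^\infty\to0$,
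$$\|A\psi^\infty(t)\|\lesssim\|(H+i)^{-1}\psi^\infty\|\le\|v\|+\|Wv\|\to0\quad\text{in probability}.$$

*Low frequencies.* Under (L) we have $\psi^0\to0$, and the proof is complete. Otherwise $V\ge0$, and energy conservation gives
$$\mathbb E\sup_u\|\nabla\psi^0(u)\|^2\le\|\nabla\psi^0\|^2+2\,\mathbb E\langle\psi^0,W\psi^0\rangle\lesssim\rho_\varepsilon^2+\varepsilon .$$
Put $a_0(X)=a(X,0)$. It follows that $A\psi^0(t)=a_0(\varepsilon x)\psi^0(t)+o(1)$ in probability. This vector concentrates at zero momentum. By (23) and (L) for $\psi^1$, it is asymptotically orthogonal to $\psi^1(t)$. Finally,
$$\Big|\frac d{du}\langle\psi^0(u),a_0(\varepsilon x)\psi^0(u)\rangle\Big|\lesssim\|\nabla\psi^0(u)\| .$$
Thus $\psi^0$ contributes $\int_{p=0}a\,d\mu_0=\int_{p=0}P_ta\,d\mu_0$. ∎

### Proof of Theorem 3

By unitarity and density, assume $\hat\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Since the limit is a probability measure, we may take $b\in C_c^\infty$.

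The symbols $a=\theta_2(p)b(X/\sqrt t)$ are bounded in $C^N$. By Theorem 1 and (23), the left side equals $\langle\psi,\mathrm{Op}(P_ta)\psi\rangle+o(1)$ in probability.

The Wigner function of $\psi$ is a fixed Schwartz function, and $|\nabla_XP_ta|\lesssim1$. So this expression equals
$$\int|\hat\psi(p)|^2\;\mathbb E_p\Big[b\Big(t^{-1/2}\int_0^tp_u\,du\Big)\Big]dp+o(1).$$

Consider a sphere on which $\mathcal T(p,p)$ does not vanish. The jump kernel is continuous there, and positive near the diagonal. The sphere is compact and connected, so some iterate of the kernel is bounded below. The jump process therefore satisfies Doeblin's condition.

Unitarity of the scattering matrix makes the uniform measure invariant, so the stationary mean of $p_u$ is zero. The central limit theorem for uniformly ergodic Markov processes shows that the inner expectation tends to $\int b\,d\gamma_{|p|}$. Dominated convergence completes the proof. ∎
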